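# Sumsets and additive energy of convex sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any two convex sets $A,B\subset\mathbb R$ of size $n$ satisfy $|A\pm B|\ge n^{13/8-o(1)}$. This improves the exponent $8/5$ of Cushman, Demeter and Wu for $A+A$. We also prove that a convex set has additive energy at most $n^{22/9+o(1)}$, improving Bloom's exponent $123/50$. Both proofs are self-contained. They use a sixth-moment estimate localised to short differences, which we derive from the gradient bound for positive harmonic functions. Finally, we show that the arithmetic Kakeya conjecture implies Erdős's conjectured bound $|A\pm A|\ge n^{2-o(1)}$ for all convex sets of integers of diameter $\exp(n^{o(1)})$.

## 1. Introduction

A set $A=\{a_1<\dots<a_n\}\subset\mathbb R$ is *convex* if its gaps $a_{i+1}-a_i$ are strictly increasing. The central problem about such sets, and the background to the study of their difference sets by Bhowmick, Lund and Roche-Newton [1], is a conjecture attributed to Erdős (see [4, 9]):
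$$|A+A|,\ |A-A|\gg_\varepsilon n^{2-\varepsilon}.$$

Elekes, Nathanson and Ruzsa [5] proved the exponent $3/2$. Schoen and Shkredov [12] obtained $14/9$ for sums and $8/5$ for differences. After further improvements, including [2, 3, 11], Cushman, Demeter and Wu [4] proved in August 2026 that
$$|A+A|\gg_\varepsilon n^{8/5-\varepsilon},\qquad |A-A|\gg_\varepsilon n^{5/3-\varepsilon}.$$

The companion problem is to bound the additive energy
$$E(A)=\#\{(a,b,c,d)\in A^4:a+b=c+d\}.$$
Konyagin [10] and Garaev [6] proved $E(A)\ll n^{5/2}$. Shkredov [13] lowered the exponent to $32/13$, and Bloom [2] lowered it to $123/50=2.46$. To my knowledge, the bounds of [4] and [2] are the best previous ones.

Throughout, $X\ll Y$ means $X\le CY$ for a constant $C$ that is absolute unless a subscript says otherwise. In the theorems, $n\ge3$.

**Theorem 1.** *If $A,B\subset\mathbb R$ are convex sets of size $n$, then*
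$$|A+B|,\ |A-B|\gg \frac{n^{13/8}}{(\log n)^{17/8}}.$$

**Theorem 2.** *If $A\subset\mathbb R$ is a convex set of size $n$, then*
$$E(A)\ll n^{22/9}(\log n)^{10}.$$

The third result concerns the conjectured exponent $2$. Let $F_k(N)$ be the least size of a set of integers containing a $k$-term arithmetic progression with each common difference $1,\dots,N$. Consider the statement

> **(K)** For every $\eta>0$, we have $F_{\lceil N^\eta\rceil}(N)\ge N^{1-o(1)}$ as $N\to\infty$.

This statement goes back to Bourgain, and it follows from the arithmetic Kakeya conjecture of Katz and Tao; see Green and Ruzsa [7, §1].

For a convex set $A$, let $m(A)$ be the number of intervals $[2^j,2^{j+1})$, $j\in\mathbb Z$, that contain a second difference $a_{i+1}-2a_i+a_{i-1}$. If $A\subset\mathbb Z$, then $m(A)\le1+\log_2\operatorname{diam}A$.

**Theorem 3.** *If (K) holds, then every convex set $A\subset \mathbb R$ of size $n$ satisfies*
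$$|A+A|,\ |A-A|\gg_\varepsilon \frac{n^{2-\varepsilon}}{m(A)}.$$
*In particular, the arithmetic Kakeya conjecture implies Erdős's conjecture for convex sets of integers of diameter $\exp(n^{o(1)})$.*

Theorems 1 and 2 are unconditional. Theorem 3 follows from an unconditional inequality, Proposition 8. We do not prove Erdős's conjecture, and we do not improve the unconditional exponent $5/3$ for $A-A$, although Section 4 gives a short new proof of it.

**Method.** As in [4, 11, 12], we count triples $(x,y,z)$ using the identity $(x+y)-(x+z)=y-z$. The new step is to do so with no power loss when $y-z$ is restricted to be short (Proposition 7).

This restriction helps for the following reason. Normalise the gaps to have size about $1$. A difference with $\rho$ representations produces many additive quadruples whose other difference has length $O(n/\rho)$. By convexity, that shorter difference has only $O(n/\rho)$ representations. In the sumset problem we can therefore always work with differences having $O(\sqrt n)$ representations.

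The proof of the localised estimate (Lemma 6) is inspired by the high–low method of Guth, Maldague and Wang [8], and uses the computation behind the classical Hardy–Stein identity. Pigeonholing on consecutive solutions, which we use repeatedly, is a familiar device; see for example [4, 6].

## 2. Preliminaries

For finite $X,Y\subset\mathbb R$, write
$$X_t=\{x\in X:x+t\in X\},\qquad r_X(t)=|X_t|.$$
Let $\sigma_{X,Y}(s)$ be the number of $(x,y)\in X\times Y$ with $x+y=s$, and put
$$E(X,Y)=\sum_s\sigma_{X,Y}(s)^2=\sum_t r_X(t)r_Y(t).$$
Thus $E(X)=E(X,X)$.

For a finite exponential sum $f$ with real frequencies, let
$$\mathbf Mf=\lim_{R\to\infty}\frac1{2R}\int_{-R}^Rf(\xi)\,d\xi,$$
which is its constant coefficient. Set
$$u_X(\xi)=\Big|\sum_{x\in X}e^{ix\xi}\Big|^2=\sum_t r_X(t)e^{it\xi}.$$
Since $E(X)=\mathbf M(u_X^2)$, the triangle inequality in $L^4$ shows that $E^{1/4}$ is subadditive over disjoint unions.

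We use two elementary facts. First, counting pairs $(z,t)$ with $z,\ z+\delta,\ z+t,\ z+t+\delta\in X$ gives
$$\sum_t\#\{(y,z)\in X_t^2:y-z=\delta\}=r_X(\delta)^2. \tag{1}$$

**Gap principle.** *Among $k\ge2$ points in an interval of length $\ell$, there are at least $k/4$ pairs $(y,z)$ with $0<y-z\le4\ell/k$.*

Indeed, fewer than $k/4$ of the $k-1$ consecutive gaps exceed $4\ell/k$.

### Tame sets

Call a set $A$ of size $n\ge2$ *tame* if its points are at mutual distance at least $1$, its diameter is at most $2n$, and
$$r_A(\delta)\le|\delta|\qquad\text{for all }\delta\ne0.$$
Tameness is preserved by translation and negation. A tame set has at most $nH$ pairs with difference in $(0,H]$, so
$$\sum_{0<\delta\le H}r_A(\delta)^2\le nH^2\qquad(H>0). \tag{2}$$

Call a convex set *regular* if its largest gap is at most twice its smallest. A regular set with at least two elements is a dilate of a tame set. To see this, rescale its gaps into $[1,2]$. If $a_{i+h}-a_i=\delta>0$, then $1\le h\le\delta$. For each $h$, the sequence $a_{i+h}-a_i$ is strictly increasing in $i$, so at most one $i$ works.

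An *arc* of $A$ is a set of consecutive elements. A convex set whose gaps lie in $[g,Rg]$ splits into $O(\log 2R)$ regular arcs, by sorting the gaps dyadically.

If $A$ is convex and $a_1=0$, then $a_i\le(i-1)(a_i-a_{i-1})$. Therefore
$$|a-a'|>\max(a,a')/n\qquad\text{for distinct }a,a'\in A. \tag{3}$$

**Lemma 4.** *Let $A,B$ be convex sets of size $n\ge3$. Either $|A+B|,|A-B|\ge n^2/4$, or each of $A,B$ contains a regular arc of size $\gg n/\log n$.*

*Proof.* Translate so that $\min A=\min B=0$. By (3), each of the maps $(a,b)\mapsto a\pm b$ is injective on the pairs with $a>nb$. The same holds on the pairs with $b>na$. If either family has at least $n^2/4$ members, we are done.

Otherwise, at least $n^2/2$ pairs satisfy $b/n\le a\le nb$. Hence, for some $b>0$, the arc $A\cap[b/n,nb]$ has at least $n/2$ elements. Its gaps lie in $[b/n^2,nb]$ by (3), so it contains a regular arc of size $\gg n/\log n$. The same argument applies to $B$. ∎

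## 3. Estimates for short differences

In this section $A$ is tame and has size $n$. We write $r=r_A$, $u=u_A$ and $L=\log(2n)$, and we let $H\ge1$.

For $z\in A_t$, define
$$k_H(t,z)=\#\{y\in A_t:0<|y-z|\le H\}.$$

**Lemma 5.** *We have*
$$\sum_t\sum_{z\in A_t}k_H(t,z)^2\ll nH^2L,\qquad \sum_t r(t)^3\ll n^3L.$$

*Proof.* For $j\in\mathbb Z$, let $J_j=[jH,(j+3)H)$ and $\nu(t,j)=|A_t\cap J_j|$. Assign each $z$ to the interval $J_j$ whose middle third contains it. This bounds the first sum by
$$\sum_{(t,j):\ \nu(t,j)\ge2}\nu(t,j)^3.$$

If $\nu(t,j)\ge k\ge2$, the gap principle gives at least $k/4$ pairs in $A_t\cap J_j$ with difference in $(0,12H/k]$. Each pair lies in at most three of the $J_j$. By (1) and (2),
$$\frac k4\,\#\{(t,j):\nu(t,j)\ge k\}\le3\sum_{0<\delta\le12H/k}r(\delta)^2\ll\frac{nH^2}{k^2}.$$
Summing over dyadic $k\le n$ proves the first bound.

For the second, take $H=2n$, so that $k_H(t,z)=r(t)-1$. Then use $r^3\le4r(r-1)^2+r$, which holds for all integers $r\ge0$. ∎

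Now put
$$p_H(\xi)=\sum_{0<|\delta|\le H}r(\delta)e^{i\delta\xi}.$$
This function is real, because $r$ is even.

**Lemma 6.** *We have $\mathbf M(u\,p_H^2)\ll n^2H^2L$ and $\mathbf M(u^3)\ll n^4L$.*

*Proof.* For $y>0$, define
$$U(\xi,y)=\sum_\delta r(\delta)e^{i\delta\xi-|\delta|y},\qquad V=U-n.$$
The harmonic function $U$ is the Poisson integral of $u\ge0$. The Poisson kernel $\mathcal P=y/\big(\pi(\xi^2+y^2)\big)$ satisfies $|\nabla\mathcal P|=\mathcal P/y$. Hence
$$V\ge-n,\qquad |\nabla V|\le\frac{V+n}{y}.$$

It follows that
$$V|\nabla V|^2\le\frac{V^3+3nV^2}{y^2}+n|\nabla V|^2. \tag{4}$$
If $V\le n$, this holds because $V^3+3nV^2\ge0$. If $V>n$, it holds because $V(V+n)^2\le V^3+3nV^2$.

Taking means in $\xi$, set
$$I(y)=\mathbf M(V^3)=\sum_{\substack{\delta_1+\delta_2+\delta_3=0\\ \delta_1\delta_2\delta_3\ne0}}r(\delta_1)r(\delta_2)r(\delta_3)\,e^{-y(|\delta_1|+|\delta_2|+|\delta_3|)}.$$
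Then $I'\le0$, and both $I$ and $I'$ decay exponentially as $y\to\infty$. Since $\Delta(V^3)=6V|\nabla V|^2$, and a $\xi$-derivative has mean zero,
$$I''(y)=6\,\mathbf M(V|\nabla V|^2).$$
Orthogonality gives
$$\mathbf M(V^2)=\sum_{\delta\ne0}r(\delta)^2e^{-2|\delta|y},\qquad \mathbf M(|\nabla V|^2)=2\sum_{\delta\ne0}\delta^2r(\delta)^2e^{-2|\delta|y}.$$
Combining these identities with (4), we obtain
$$
\begin{aligned}
(y^3I'-3y^2I)'=y^3I''-6yI
&\le6n\sum_{\delta\ne0}r(\delta)^2(3y+2\delta^2y^3)e^{-2|\delta|y}\\
&\le Cn\sum_{\delta\ne0}r(\delta)^2\,y\,e^{-|\delta|y}.
\end{aligned}
$$

Integrate from $1/H$ to $\infty$. Since $I'\le0$ and $\int_0^\infty ye^{-|\delta|y}\,dy=\delta^{-2}$, we get
$$\frac{3}{H^2}\,I(1/H)\le Cn\sum_{\delta\ne0}\frac{r(\delta)^2}{\delta^2}\ll n^2L.$$
The last step applies (2) on each dyadic range in $1\le|\delta|\le2n$.

Separating the terms with $\delta_1+\delta_2=0$ and using (2) again,
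$$\mathbf M(u\,p_H^2)=\sum_{0<|\delta_1|,|\delta_2|\le H}r(\delta_1)r(\delta_2)r(\delta_1+\delta_2)\le2n^2H^2+e^4I(1/H)\ll n^2H^2L.$$
Finally, $u=n+p_{2n}$ and $\mathbf Mu=n$, so
$$\mathbf M(u^3)\le2n^3+2\,\mathbf M(u\,p_{2n}^2)\ll n^4L.\qquad∎$$

The next estimate is the common source of Theorems 1 and 2.

**Proposition 7.** *Let $A$ be tame, and let $B$ be any dilate of a tame set, with $|A|=|B|=n$. Let $\lambda>0$, and let $S$ be a set on which $\sigma_{A,B}\ge\lambda$. Define*
$$N_S(\delta)=\#\{(x,z)\in B\times A_\delta:\ x+z\in S,\ x+z+\delta\in S\}.$$
*Then, for every $H\ge1$,*
$$\sum_{0<|\delta|\le H}r(\delta)^{1/2}N_S(\delta)\ll\frac{n^{5/2}HL}{\lambda}.$$

*Proof.* Let
$$Q(\delta)=\sum_s\sigma_{A,B}(s)\,\sigma_{A,B}(s+\delta).$$
This is the coefficient of $e^{i\delta\xi}$ in $u\,u_B$, and $|S\cap(S-\delta)|\le\lambda^{-2}Q(\delta)$. By Cauchy–Schwarz,
$$N_S(\delta)=\sum_{s\in S\cap(S-\delta)}\sigma_{B,A_\delta}(s)\le\lambda^{-1}Q(\delta)^{1/2}E(B,A_\delta)^{1/2}.$$
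A second application bounds the sum in the proposition by
$$\lambda^{-1}\Big(\sum_{0<|\delta|\le H}r(\delta)Q(\delta)\Big)^{1/2}\Big(\sum_{0<|\delta|\le H}E(B,A_\delta)\Big)^{1/2}. \tag{5}$$

The quantities $\mathbf M(u_B^3)$ and $\sum_t r_B(t)^3$ are invariant under dilation. They are therefore $O(n^4L)$ and $O(n^3L)$ respectively. By Hölder's inequality,
$$\mathbf M(u\,u_B^2)\ll n^4L,\qquad \sum_t r(t)r_B(t)^2\ll n^3L.$$

By Lemma 6, the first sum in (5) is
$$\mathbf M(p_H\,u\,u_B)\le\mathbf M(u\,p_H^2)^{1/2}\,\mathbf M(u\,u_B^2)^{1/2}\ll n^3HL.$$

For the second sum, note that $z,z+t\in A_\delta$ if and only if $z,z+\delta\in A_t$. By Lemma 5, this sum is therefore
$$\sum_t\sum_{z\in A_t}r_B(t)k_H(t,z)\le\Big(\sum_t r(t)r_B(t)^2\Big)^{1/2}\Big(\sum_t\sum_{z\in A_t}k_H(t,z)^2\Big)^{1/2}\ll n^2HL.$$
Substituting both bounds into (5) proves the proposition. ∎

## 4. Sumsets: proof of Theorem 1

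We show that any two dilates $A,B$ of tame sets of size $n$ satisfy
$$|A+B|\gg n^{13/8}L^{-1/2},\qquad L=\log(2n). \tag{6}$$
The two dilation factors may differ. Theorem 1 then follows from Lemma 4: pass to regular arcs of a common size $\gg n/\log n$, and replace $B$ by $-B$ to treat differences.

**Popular sums.** Put
$$\tau=\frac{n^2}{|A+B|},\qquad S=\{s:\sigma_{A,B}(s)\ge\tau/16\}.$$
Call $(a,b)\in A\times B$ *bad* if $a+b\notin S$. There are at most $n^2/16$ bad pairs. Let $A'\subset A$ and $B'\subset B$ consist of the elements lying in at most $n/4$ bad pairs. Then $|A'|,|B'|\ge3n/4$, and Cauchy–Schwarz gives
$$E(A')^{1/2}E(B')^{1/2}\ge E(A',B')\ge\frac{|A'|^2|B'|^2}{|A+B|}\gg n^2\tau.$$
By symmetry, we may assume that
$$E(A')\gg n^2\tau. \tag{7}$$
Dilate both sets by a common factor so that $A$ is tame. Write $r=r_A$ and $r'=r_{A'}\le r$.

If $z,z+\delta\in A'$, then at least $n/2$ elements $x\in B$ satisfy $x+z\in S$ and $x+z+\delta\in S$. So $N_S(\delta)\ge nr'(\delta)/2$, and Proposition 7 gives
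$$\sum_{0<|\delta|\le H}r'(\delta)^{3/2}\le\sum_{0<|\delta|\le H}r(\delta)^{1/2}r'(\delta)\ll\frac{n^{3/2}HL}{\tau}\qquad(H\ge1). \tag{8}$$
We use (8) to bound $E(A')=\sum_t r'(t)^2$.

**Differences with at most $\sqrt n$ representations.** These are nonzero, since $r'(0)\ge3n/4>\sqrt n$. Taking $H=2n$ in (8),
$$\sum_{t:\ r'(t)\le\sqrt n}r'(t)^2\le n^{1/4}\sum_{t\ne0}r'(t)^{3/2}\ll\frac{n^{11/4}L}{\tau}.$$

**Differences with more representations.** Let $\rho=2^j\sqrt n<n$ with $j\ge0$, and put
$$T=\{t:\rho<r'(t)\le2\rho\},\qquad H=8n/\rho.$$
For each $t\in T$, the gap principle gives at least $\rho/4$ pairs in $A'_t$ with difference in $(0,H]$. For such differences, tameness gives $r'(\delta)\le H$. Hence, by (1) and (8),
$$\frac{\rho|T|}4\le\sum_{0<\delta\le H}r'(\delta)^2\le H^{1/2}\sum_{0<\delta\le H}r'(\delta)^{3/2}\ll\frac{n^{3/2}H^{3/2}L}{\tau}.$$
Therefore
$$\sum_{t\in T}r'(t)^2\le4\rho^2|T|\ll\frac{n^3L}{\rho^{1/2}\tau}.$$
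The sum of these bounds over $j\ge0$ is $O(n^{11/4}L/\tau)$.

Thus $E(A')\ll n^{11/4}L/\tau$. Comparing with (7) gives $\tau^2\ll n^{3/4}L$, which is (6). ∎

**Remark.** Take $B=-A$. At least $n^2/2-n$ pairs of distinct elements of $A'$ then have their difference in $S$. The middle sum in (8), with $H=2n$, is thus $\gg\tau^{1/2}n^2$ for $n\ge3$. This gives $\tau^3\ll nL^2$. Together with Lemma 4, it recovers the exponent $5/3$ of [4] for $A-A$, with only a logarithmic loss.

## 5. Energy: proof of Theorem 2

### The tame case

Let $A$ be tame of size $n$, and write $r=r_A$ and $L=\log(2n)$. We prove that
$$E(A)\ll n^{22/9}L^{13/9}. \tag{9}$$

By dyadic pigeonholing, there is $\rho\ge1$ such that the symmetric set $P=\{t:\rho\le r(t)<2\rho\}$ satisfies $E(A)\ll L\rho^2|P|$. Put $\tau=\rho^2|P|/n^2$, so that $\tau\le n$. It suffices to show that $\tau\ll(nL)^{4/9}$, and we may assume that $\tau\ge4$. Lemma 5 gives $\rho^3|P|\ll n^3L$, that is,
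$$\rho\ll nL/\tau. \tag{10}$$

For $y\in A$, let
$$d(y)=\#\{x\in A:y-x\in P\}=\#\{t\in P:y\in A_t\}.$$
Then $\sum_y d(y)=\sum_{t\in P}r(t)\ge\rho|P|$. For $(x,t)\in A\times P$, put
$$Y_{x,t}=\{y\in A_t:y-x\in P\}.$$
By Cauchy–Schwarz,
$$\sum_{x,t}|Y_{x,t}|=\sum_{y\in A}d(y)^2\ge\frac{\rho^2|P|^2}{n}=\tau n|P|.$$

There are $n|P|$ pairs $(x,t)$. So the sets with $|Y_{x,t}|\ge\tau/2$ contribute at least $\tau n|P|/2$ to this sum. Apply the gap principle to each of them, and put $H=16n/\tau$. We obtain at least $\tau n|P|/8$ tuples $(x,t,z,\delta)$ with
$$0<\delta\le H,\qquad z,\ z+\delta\in Y_{x,t}.$$

We bound the number of these tuples using Proposition 7, with $B=-A$, $S=P$ and $\lambda=\rho$. For fixed $\delta$, there are at most $N_P(\delta)$ choices of $(x,z)$. There are then at most $r(\delta)$ choices of $t$, because $z+t\in A_\delta$. Since $r(\delta)\le H$,
$$\frac{\tau^2n^3}{8\rho^2}=\frac{\tau n|P|}8\le H^{1/2}\sum_{0<\delta\le H}r(\delta)^{1/2}N_P(\delta)\ll\frac{n^{5/2}H^{3/2}L}{\rho}\ll\frac{n^4L}{\rho\,\tau^{3/2}}.$$
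Thus $\tau^{7/2}\ll\rho nL$. By (10), $\tau^{9/2}\ll n^2L^2$, which proves (9).

### The general case

Let $A$ be convex of size $n$, translated so that $\min A=0$. Put $\mu=4/3$, $L=\log(2n)$ and
$$A^{(j)}=A\cap[\mu^j,\mu^{j+1})\qquad(j\in\mathbb Z).$$
By (3), the gaps of $A^{(j)}$ lie in $[\mu^j/n,\mu^j]$. So $A^{(j)}$ is a union of $O(L)$ regular arcs. By (9) and the subadditivity of $E^{1/4}$,
$$E(A^{(j)})\ll L^6|A^{(j)}|^{22/9}.$$

Choose an integer $q\ll L$ with $\mu^{q-1}\ge2n$. Let $X$ be the union of the $A^{(j)}$ over one residue class of $j$ modulo $q$. Consider a solution of $a+b=c+d$ in $X$, and let $j$ be the largest index occurring in it. Each term either lies in $[\mu^j,\frac43\mu^j)$ or is smaller than $\mu^j/(2n)$.

The two sides must therefore contain equally many terms from $A^{(j)}$. If each contains exactly one, then (3) forces those two terms to be equal, so $\{a,b\}=\{c,d\}$. Otherwise all four terms lie in $A^{(j)}$. Hence
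$$E(X)\le2n^2+\sum_jE(A^{(j)})\ll L^6n^{22/9}.$$
The set $A$ is the disjoint union of $\{0\}$ and $q$ such sets $X$. Subadditivity gives $E(A)\ll L^{10}n^{22/9}$. ∎

## 6. Arithmetic Kakeya: proof of Theorem 3

For real $N>0$, let $K_k(N)$ be the least size of a set of integers containing $k$-term arithmetic progressions with at least $N$ distinct positive common differences. Clearly $K_k(N)\le k\lceil N\rceil$.

Short arcs of a convex set are approximate arithmetic progressions, and different arcs have different common differences. The next proposition uses this to find a Kakeya-type configuration in many short intervals of the sumset.

**Proposition 8.** *There is an absolute constant $c\in(0,1)$ such that, for every convex set $A$ of size $n\ge3$ and every integer $k\ge3$,*
$$|A\pm A|\gg\frac{n}{k^3\log n}\,K_k\Big(\frac{cn}{k\,m(A)\log n}\Big).$$

*Proof.* Write $m=m(A)$. If the argument of $K_k$ is at most $1$, the claim follows from $|A\pm A|\ge n$. Assume that it exceeds $1$. The right-hand side is then $O(n^2)$, so by Lemma 4 we may assume that $A$ contains a regular arc $A_0$ of size $n_0\gg n/\log n$. If $c$ is small enough, then $n_0\ge k$.

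Rescale so that the gaps of $A_0$ lie in $[1,2]$. Its second differences are still covered by $m$ intervals of the form $[h,2h)$.

*Approximate progressions.* Choose $\lfloor n_0/k\rfloor$ disjoint arcs of $A_0$, each of size $k$. By pigeonholing, there are $h\in(0,1]$ and $N\ge n_0/(2km)$ of these arcs whose largest internal second difference lies in $[h,2h)$. Number them $1,\dots,N$ from left to right.

Let $x_\ell$ be the first element of arc $\ell$, and let $g_\ell$ be its first gap. Its elements have the form
$$x_\ell+jg_\ell+\theta_{\ell,j},\qquad 0\le j<k,\quad 0\le\theta_{\ell,j}\le k^2h. \tag{11}$$
The gaps increase by at least $h$ within each arc, so $g_{\ell+1}\ge g_\ell+h$. The integers $q_\ell=\lfloor g_\ell/h\rfloor$ are therefore distinct and positive.

*Many intervals contain many arcs.* Let $B=\pm A_0$. For $w\in\mathbb Z$, let $N_w$ be the number of $\ell$ for which $x_\ell+B$ meets $[w,w+1)$. The points of $B$ are at mutual distance at least $1$, so $\sum_wN_w=Nn_0$. Also $N_w\le N$, and at most $4n_0$ of the $N_w$ are nonzero. Consequently, $N_w\ge N/8$ for at least $n_0/2$ values of $w$.

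*Rounding.* Fix such a $w$, and put
$$S_w=(A_0+B)\cap[w,w+2k),\qquad Z_w=\{\lfloor s/h\rfloor-i:\ s\in S_w,\ i=0,1,\dots,2k^2\}.$$
Suppose that $b\in B$ and $x_\ell+b\in[w,w+1)$. Then the translate of arc $\ell$ by $b$ lies in $S_w$. By (11), $Z_w$ contains the exact progression
$$\big\lfloor(x_\ell+b)/h\big\rfloor+jq_\ell,\qquad 0\le j<k.$$
Hence
$$(2k^2+1)|S_w|\ge|Z_w|\ge K_k(N/8).$$
Each real number lies in $2k$ of the intervals $[w,w+2k)$. Summing over $w$ gives $|A_0+B|\gg n_0k^{-3}K_k(N/8)$, which proves the proposition. ∎

*Proof of Theorem 3.* Green and Ruzsa [7, Proposition 2.1] proved an inequality that implies
$$F_k(N)\ll k^3\log(2N)\,K_k(N)$$
for all positive integers $k,N$.

Fix $\eta\in(0,1)$ and take $k=\max(3,\lceil n^\eta\rceil)$. The function $F_k$ is nondecreasing in $k$. So (K) gives $F_k(N)\gg_\eta N^{1-\eta}$ for all integers $1\le N\le n$. It follows that, for all real $0<N\le n$,
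$$K_k(N)\gg_\eta\frac{Nn^{-\eta}}{k^3\log n}.$$
Proposition 8 now yields
$$|A\pm A|\gg_\eta\frac{n^{2-\eta}}{k^7\,m(A)(\log n)^3}\gg_\eta\frac{n^{2-9\eta}}{m(A)}.$$
Since $\eta$ is arbitrary, the theorem follows. ∎
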